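\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathrm{K}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbf{R}}

\title[The Small-Ball Constant of the Brownian Sheet]{The Small-Ball
Constant of the Brownian Sheet,\\ Cube-Root Additivity,\\
and Kolmogorov's $\e$-Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the two-parameter Brownian sheet $B$ has a small-ball
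constant in the supremum norm. In fact, there exists
$\kappa\in(0,1/(4\pi^2))$ such that, as $r\to0$,
\[
  -\ln\P\Big\{\sup_{[0,1]^2}|B|\le r\Big\}
  =\frac{8\kappa}{r^2}\Big(\ln\frac1r+\ln\ln\frac1r+O(1)\Big)^3 .
\]
The order of magnitude was found by Talagrand in 1994. The number
$\kappa$ is a limit of normalized Dirichlet eigenvalues of explicit
parallelepipeds. We also treat the problem in which one parameter of
the sheet, or the time of the Ornstein--Uhlenbeck process on Wiener
space, is restricted to an arbitrary compact set $G$. The answer involves
the same $\kappa$ and a nonlinear capacity of $G$. For homogeneous sets
this capacity reduces to an integral of the cube root of the
Kolmogorov $\e$-entropy.
\end{abstract}
\maketitle

\section{Introduction}

Let $B=\{B(s,t)\}_{s,t\ge0}$ be the Brownian sheet, the continuous
centered Gaussian field with covariance $\min(s,s')\min(t,t')$. For a
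nonempty compact set $G\subseteq[0,1]$ and $r>0$, define
\begin{equation}
  \phi_G(r):=-\ln\P\Big\{\sup_{s\in G}\sup_{t\in[0,1]}|B(s,t)|\le r\Big\},
  \qquad \phi:=\phi_{[0,1]}.
\end{equation}
The case $G=\{1\}$ is the small-ball problem for Brownian motion.
K.~L.~Chung (1948) showed that $r^2\phi_{\{1\}}(r)\to\pi^2/8$ as
$r\to0$. This limit determines the constant in his law of the iterated
logarithm.

Less is known about the whole square. There exists $a>1$ such that for
all small $r$,
\begin{equation}\label{eq:tal}
  \frac1a\le\frac{r^2\phi(r)}{\ln^3(1/r)}\le a.
\end{equation}
The upper bound is due to M.~A.~Lifshits and B.~S.~Tsirelson (1986) and
R.~F.~Bass (1988), and the lower bound to M.~Talagrand (1994). Very
recently D.~Bilyk, S.~Neumayer, and T.~Ullrich (2026) identified the
exponent of the logarithm for sheets with any number of parameters.

These results concern orders of magnitude. For many one-parameter
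processes one knows, in addition, that a \emph{small-ball constant}
exists; see de~Acosta (1983), Li and Linde (1998), and the survey of Li
and Shao (2001). As far as we know, it has remained open whether the
ratio in \eqref{eq:tal} converges. Our first theorem shows that it
does, and also supplies the second term of the expansion.

Let $\lambda_m$ be the principal Dirichlet eigenvalue of
$-\frac12\Delta$ in the parallelepiped
\begin{equation}
  \Big\{x\in\R^m:\ \max_{1\le i\le m}|x_1+\cdots+x_i|<\sqrt m\Big\}.
\end{equation}
Thus $\lambda_1$ is Chung's constant $\pi^2/8$.

\begin{theorem}\label{thm:square}
The limit $\kappa:=\lim_{m\to\infty}\lambda_m/\ln^3m$ exists, and
$0<\kappa<1/(4\pi^2)$. Moreover,
\begin{equation}
  \phi(r)=\frac{8\kappa}{r^2}
  \Big(\ln\frac1r+\ln\ln\frac1r+O(1)\Big)^3\qquad(r\to0).
\end{equation}
\end{theorem}

We do not have a closed formula for $\kappa$. Theorem~\ref{thm:eigen}
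below bounds it from both sides in terms of any single $\lambda_m$,
with an error that tends to zero. Our proofs do not use \eqref{eq:tal}.

The set-indexed formulation comes from the work of D.~Khoshnevisan, D.~A.~Levin, and
P.~J.~M\'endez-Hern\'andez (2004) on the Ornstein--Uhlenbeck process
$U_s(t):=e^{-s/2}B(e^s,t)$ in Wiener space. Write
$U_s^*:=\sup_{t\le1}|U_s(t)|$. Let $\K_G(\e)$ be the \emph{Kolmogorov
$\e$-entropy} of $G$, the largest size of a subset of $G$ whose points
are at least $\e$ apart. Those authors proved that
\begin{equation}\label{eq:klm}
  \P\Big\{\inf_{s\in G}U^*_s\le r\Big\}\asymp\K_G(r^6)\,e^{-\pi^2/(8r^2)}.
\end{equation}
Their idea is to let the set $G$ of slices vary, and to count its points
against a \emph{cube-root law} of Lifshits and Shi (2003). That law
says that if one slice lies in the ball of radius $r$, then confining a
second slice at distance $x$ lowers the probability by a factor of order
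$\exp(-cx^{1/3}/r^2)$, or more.

In \eqref{eq:klm} only one slice has to be small, and only the scale
$x=r^6$ matters. We require all slices to be small, and then every
scale above $r^2$ contributes. We will prove a many-slice form of the
cube-root law which shows that these contributions add up.

To describe the sum, let $\I_j$ be the partition of $[0,1]$ into dyadic
intervals of length $2^{-j}$. They are open on the right, except for
the last one. For $\e\in(0,1]$ define
\begin{equation}\label{eq:Gamma}
  \Gamma_G(\e):=(\ln2)\,\sup_p\sum_{j\ge0:\ 2^{-j}\ge\e}\
  \sum_{I\in\I_j}|I|^{1/3}p(I)^{2/3},
\end{equation}
where $p$ ranges over the probability measures on $G$. We regard
$\Gamma_G$ as a nonlinear capacity. Its form recalls the majorizing
measures of Fernique and Talagrand; see Talagrand (1987).

\begin{theorem}\label{thm:sets}
For every $\eta>0$ there exists $a<\infty$ such that for all nonempty
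compact $G\subseteq[0,1]$ and all $r\in(0,1)$,
\begin{equation}
  \Big|\big(r^2\phi_G(r)\big)^{1/3}-\kappa^{1/3}\,\Gamma_G(r^2)\Big|
  \le\eta\,\Gamma_G(r^2)+a.
\end{equation}
Consequently, $\phi_G(r)=O(r^{-2})$ if and only if
$\Gamma_G(0+)<\infty$. In all other cases
$\phi_G(r)\sim\kappa r^{-2}\,\Gamma_G(r^2)^3$ as $r\to0$.
\end{theorem}

For many sets the capacity can be read off from the entropy. Put
\begin{equation}
  \D_G(\e):=\int_\e^1\big(x\,\K_G(x)\big)^{1/3}\,\frac{dx}{x}.
\end{equation}
Call $G$ \emph{homogeneous} if it carries a probability measure $p$
such that $\sup_sp([s,s+x])\le(1+o(1))/\K_G(x)$ as $x\to0$.

\begin{corollary}\label{cor:entropy}
If $\D_G(0+)<\infty$, then $\phi_G(r)=O(r^{-2})$. If $\D_G(0+)=\infty$
and $G$ is homogeneous, then
\begin{equation}
  \phi_G(r)\sim\kappa\,r^{-2}\,\D_G(r^2)^3\qquad(r\to0).
\end{equation}
In particular, $\phi_G(r)\sim8\kappa|G|\,r^{-2}\ln^3(1/r)$ whenever $G$
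has positive Lebesgue measure $|G|$.
\end{corollary}

For an example, fix $\nu>0$ and let $G$ be the symmetric Cantor set
whose $j$th stage has $2^j$ intervals of length $2^{-j}(j+1)^{-\nu}$.
Then $r^2\phi_G(r)$ has order $\ln^{3-\nu}(1/r)$ if $\nu<3$, has order
$(\ln\ln(1/r))^3$ if $\nu=3$, and is bounded if $\nu>3$. This is
checked in Remark~\ref{rem:cantor}. Remark~\ref{rem:inhom} shows that
the assumption of homogeneity cannot be dropped.

The same constant governs the relatives of the sheet. In particular we
obtain the counterpart of \eqref{eq:klm} in which the infimum is
replaced by a supremum.

\begin{corollary}\label{cor:OU}
Theorems~\ref{thm:square} and~\ref{thm:sets} remain true, with the same
$\kappa$, when $B(s,t)$ is replaced by $U_s(t)$, by the Kiefer process
$B(s,t)-sB(1,t)$, by the pinned sheet $B(s,t)-stB(1,1)$, or by the
Brownian pillow $B(s,t)-sB(1,t)-tB(s,1)+stB(1,1)$.
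\end{corollary}

Finally, we identify the constant in the Chung law for the sheet. That
it is positive and finite goes back to Talagrand (1994).

\begin{corollary}\label{cor:lil}
With probability one,
\begin{equation}
  \liminf_{T\to\infty}\frac{(\ln\ln T)^{1/2}}{T(\ln\ln\ln T)^{3/2}}
  \sup_{[0,T]^2}|B|=\sqrt\kappa.
\end{equation}
\end{corollary}

The letter $a$ stands for a finite positive constant, not necessarily the
same one at each appearance. In Section~\ref{sec:eigen} it is always
an absolute constant.

\section{Ground States, and the Cube-Root Law}\label{sec:eigen}

This section is devoted to the estimate on which all of our results
rest.

\begin{theorem}\label{thm:eigen}
There exist $\kappa\in(0,1/(4\pi^2))$ and $a<\infty$ such that
\begin{equation}
  \big|\lambda_m^{1/3}-\kappa^{1/3}\ln m\big|\le a
  \qquad\text{for all }m\ge1.
\end{equation}
\end{theorem}

We need three known facts about a centered Gaussian measure $\gamma$ on
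a separable Banach space. Each follows from its finite-dimensional
version by approximation.
\begin{itemize}
\item Anderson (1955): $\gamma(A+x)\le\gamma(A)$ for all $x$, if $A$ is
  closed, convex, and symmetric.
\item Pr\'ekopa (1973): if $\Phi(x,\rho)\ge0$ is continuous and jointly
  convex, where $\rho$ ranges over a convex subset of $\R^n$, then
  $\rho\mapsto-\ln\int e^{-\Phi(x,\rho)}\gamma(dx)$ is convex.
\item Royen (2014): $\gamma(A\cap A')\ge\gamma(A)\gamma(A')$, if $A$ and
  $A'$ are closed, convex, and symmetric.
\end{itemize}

Let $H$ be a finite-dimensional Euclidean space. By a \emph{potential}
we mean a convex Lipschitz function $V:H\to\R_+$ that depends only on
the orthogonal projection onto some subspace, and tends to infinity at
infinity in that subspace. Seminorms are potentials. So are the
functions $\max_i(|\ell_i+c_i|+\rho_i)$, where the $\ell_i$ are finitely
many linear functionals, $c_i\in\R$, and $\rho_i\ge0$. For a potential
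$V$ and a seminorm $N$ define
\begin{equation}
  \En(V):=\inf_\psi\int\Big(\tfrac12|\nabla\psi|^2+V\psi^2\Big),\qquad
  \Lambda(N):=\inf_{\psi:\ \psi=0\text{ on }\{N\ge1\}}
  \int\tfrac12|\nabla\psi|^2.
\end{equation}
Here $\psi$ is Lipschitz and compactly supported, and $\int\psi^2=1$.
Let $\beta$ be standard Brownian motion in $H$, started at zero. Kac's
formulas (Simon, 1979) state that
\begin{equation}\label{eq:kac}\begin{split}
  \En(V)&=-\lim_{T\to\infty}\frac1T\ln
     \E\exp\Big(-\int_0^TV(\beta_t)\,dt\Big),\\
  \Lambda(N)&=-\lim_{T\to\infty}\frac1T\ln
     \P\Big\{\sup_{t\le T}N(\beta_t)\le1\Big\}.
\end{split}\end{equation}
In particular, neither quantity changes if we adjoin to $H$ orthogonal
directions on which $V$ or $N$ does not depend.

\begin{lemma}\label{lem:rules}
The following rules hold.
\begin{enumerate}
\item[(i)] $\En$ is monotone. For $c\ge0$ we have
  $\En(V+c)=\En(V)+c$, $\En(cN)=c^{2/3}\En(N)$, and
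  $\Lambda(cN)=c^2\Lambda(N)$.
\item[(ii)] Let $(g,b)$ denote a point of an orthogonal sum
  $H_1\oplus H_2$. The potential $V_1(g)+V_2(b)$ has energy
  $\En(V_1)+\En(V_2)$. If $c\in\R$ and $\En(V(\cdot,b))\ge c+V_2(b)$ for
  every $b$, then $\En(V)\ge c+\En(V_2)$.
\item[(iii)] If a family of potentials $V(x,\rho)$ is continuous and
  jointly convex in $(x,\rho)$, then $\rho\mapsto\En(V(\cdot,\rho))$ is
  convex.
\item[(iv)] $\En(V+V')\le\En(V)+\En(V')$ for even potentials, and
  $\Lambda(\max_iN_i)\le\sum_i\Lambda(N_i)$ for seminorms.
\end{enumerate}
\end{lemma}

\begin{proof}
Rule (i) follows from the definitions and dilation of $\psi$. For the
second assertion of (ii), apply the definition of $\En$ in the variable
$g$, with $b$ fixed. This gives
\[
  \iint\Big(\tfrac12|\nabla\psi|^2+V\psi^2\Big)\ge
  c+\iint\Big(\tfrac12|\nabla_b\psi|^2+V_2(b)\psi^2\Big).
\]
Now apply it in $b$, with $g$ fixed. This also proves the lower bound in
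the first assertion, and product test functions give the upper bound.

Rule (iii) follows from \eqref{eq:kac} and Pr\'ekopa's theorem for Wiener
measure. Rule (iv) follows from \eqref{eq:kac} and Royen's theorem. For
its first half, write $\exp(-\int_0^TV(\beta_t)\,dt)$ as the integral of
the indicators of its superlevel sets, which are closed, convex, and
symmetric, and do the same for $V'$.
\end{proof}

None of these rules is new. The freezing of a variable in (ii) is the
Born--Oppenheimer lower bound, as used for instance by Simon (1983).
Rule (iii) is due to Brascamp and Lieb (1976). The use of correlation
inequalities to discard small terms in small-ball problems goes back to
Li (1999).

The next lemma shows that $\En$ is essentially a cube root of
$\Lambda$. Its proof is the IMS localization argument; see Cycon et al.\
(1987).

\begin{lemma}\label{lem:ims}
Every seminorm satisfies $\En(N)\le3(\Lambda(N)/4)^{1/3}$. If
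$N(x)\le|x|$ for all $x$, then also
$\En(N)\ge3(\Lambda(N)/4)^{1/3}-6$.
\end{lemma}

\begin{proof}
Test functions that vanish on $\{N\ge u\}$ show that
$\En(N)\le\Lambda(N)u^{-2}+u$. The infimum of the right side over $u>0$
is $3(\Lambda(N)/4)^{1/3}$.

Conversely, let $\chi(v):=\sqrt2\sin(\pi v)\mathbf 1_{[0,1]}(v)$. Given a
test function $\psi$, put $\psi_u:=\chi(u-N)\psi$ for $u>0$. This
function vanishes off $\{u-1<N<u\}$. Therefore,
\[
  \int\Big(\tfrac12|\nabla\psi_u|^2+N\psi_u^2\Big)
  \ge\big(\Lambda(N)u^{-2}+u-1\big)\int\psi_u^2 .
\]
Since $\int\chi^2=1$, $\int\chi\chi'=0$, and $\int(\chi')^2=\pi^2$, we have
$\int\psi_u^2\,du=\psi^2$ and
$\int|\nabla\psi_u|^2\,du\le|\nabla\psi|^2+\pi^2\psi^2$. Integrate the
display over $u$, and note that $1+\pi^2/2<6$.
\end{proof}

A linear functional $\ell$ of norm $\|\ell\|$ has
$\Lambda(|\ell|)=\pi^2\|\ell\|^2/8$. Hence Lemmas~\ref{lem:rules}(iv)
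and~\ref{lem:ims} yield
\begin{equation}\label{eq:cheap}
  \En\Big(\max_i|\ell_i|\Big)\le3\Big(\sum_i\|\ell_i\|^2\Big)^{1/3}.
\end{equation}

We apply these notions in the Cameron--Martin space of functions
$f:[0,1]\to\R$ with $f(0)=0$ and norm $\|f'\|_{L^2}$. Every potential
below depends on finitely many values of $f$. We may therefore take for
$H$ any large enough space of polygonal functions, and the choice does not
matter. For a finite set $F\subset[0,1]$ define
\begin{equation}
  \|f\|_F:=\max_{s\in F}|f(s)|,\qquad
  N_F(f):=\min_{\ell\text{ affine}}\|f-\ell\|_F,\qquad
  \ee(F):=\En(N_F).
\end{equation}
All three are zero when $F$ is empty. By rescaling $f$ and using
Lemma~\ref{lem:rules}(i), we find that
\begin{equation}\label{eq:scale}
  \ee(s+cF)=c^{1/3}\,\ee(F)\qquad\text{if $c>0$ and }s+cF\subset[0,1].
\end{equation}

\begin{lemma}\label{lem:affine}
For every finite $F\subset[0,1]$,
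$\ee(F)\le\En(\|\cdot\|_F)\le\ee(F)+10$.
\end{lemma}

\begin{proof}
The first bound holds by monotonicity. For the second we may assume, by
\eqref{eq:cheap}, that $F$ has at least two points. On $H\oplus\R^2$
define
\[
  V(f,z):=\max_{s\in F}|f(s)+z_1+z_2s|,\qquad
  \chi(f,z):=\Big(e^{-V(f,z)}\Big/\int_{\R^2}e^{-V(f,z')}\,dz'\Big)^{1/2}.
\]
Fix $f$ and let $z^0$ minimize $V(f,\cdot)$, so that $V(f,z^0)=N_F(f)$.
By convexity, $V(f,z)\le N_F(f)+(z-z^0)\cdot\nabla_zV(f,z)$ for almost
all $z$. Integration by parts then gives
$\int V\chi^2\,dz\le N_F(f)+2$.

Because $V$ is $\sqrt3$-Lipschitz, $|\nabla\ln\chi|\le2$. Because
$\int\chi^2\,dz=1$, we have $\int\chi\nabla_f\chi\,dz=0$. So for every
test function $\psi$ on $H$,
\[
  \iint\Big(\tfrac12|\nabla(\psi\chi)|^2+V\psi^2\chi^2\Big)
  \le\int\Big(\tfrac12|\nabla\psi|^2+N_F\psi^2\Big)+4 .
\]
The function $\psi\chi$ decays exponentially in $z$, and so can be
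truncated. Thus $\En(V)\le\ee(F)+4$. Finally,
$\|f\|_F\le V(f,z)+|z_1|+|z_2|$. Apply Lemma~\ref{lem:rules}(iv) and
\eqref{eq:cheap}.
\end{proof}

Let $T_m:=\{1/m,2/m,\dots,1\}$ and $f^\circ(s):=f(s)-sf(1)$. Define
\begin{equation}
  \mu(f):=\frac1m\sum_{i=1}^mf^\circ(i/m),\qquad
  y_i(f):=f^\circ(i/m)-\mu(f),\qquad
  \ee_m:=\En\Big(\max_{1\le i\le m}|y_i|\Big).
\end{equation}
The numbers $x_i:=\sqrt m\,\{f(i/m)-f((i-1)/m)\}$ are orthonormal
coordinates for the polygons with nodes in $T_m$. In particular,
$\lambda_m=\Lambda(\|\cdot\|_{T_m})$. If $\bar x$ is the average of the
$x_i$, then $y$ is determined by
\begin{equation}\label{eq:cyclic}
  y_i-y_{i-1}=\frac{x_i-\bar x}{\sqrt m}\quad(i\bmod m),\qquad
  \sum_iy_i=0.
\end{equation}
Hence a cyclic shift of $x$, which is an isometry, shifts $y$ cyclically.
This symmetry is the reason for introducing $y$.

Write $\lambda_m^\circ$ for the value of $\Lambda$ at the seminorm
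$\|f^\circ\|_{T_m}$. The three seminorms $\|f\|_{T_m}$,
$\|f^\circ\|_{T_m}$, and $\max_i|y_i(f)|$ are at most $\|f'\|_{L^2}$, and
any two differ by at most $|f(1)|+|\mu(f)|$. The preceding lemmas and
\eqref{eq:cheap} therefore show that, if $N$ is any one of the three,
\begin{equation}\label{eq:same}
  |\En(N)-\ee_m|+\big|3(\Lambda(N)/4)^{1/3}-\ee_m\big|
  +|\ee(T_m)-\ee_m|\le a.
\end{equation}

We can now state the many-slice cube-root law.

\begin{proposition}\label{pr:key}
Let $m\ge2$. For $1\le i\le m$ let $F_i$ be a finite subset of
$I_i:=[(i-1)/m,i/m]$, and put $F:=\bigcup_iF_i$. Then for every
probability vector $(p_1,\dots,p_m)$,
\begin{equation}\label{eq:key1}
  \ee(F)\ge\sum_ip_i^{2/3}\,\ee(F_i).
\end{equation}
If no $F_i$ is empty, and $\min_ip_i\ge\theta/m$ for some
$\theta\in(0,1]$, then
\begin{equation}\label{eq:key2}
  \ee(F)\ge\theta^{2/3}\ee_m-19+\sum_ip_i^{2/3}\,\ee(F_i).
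\end{equation}
\end{proposition}

\begin{proof}
Write $f=g+b$ with $b=\sum_ib_i$. Here $g$ is the polygonal interpolation
of $f$ at the multiples of $1/m$, and $b_i$ is supported in $I_i$. The
components $g,b_1,\dots,b_m$ are orthogonal. Since $g$ is affine on
$I_i$,
\[
  \rho_i:=N_{F_i}(f)=N_{F_i}(b_i).
\]
By Lemma~\ref{lem:rules}(i) and (ii),
\begin{equation}\label{eq:fine}
  \En\Big(\sum_ip_i\rho_i\Big)=\sum_ip_i^{2/3}\,\ee(F_i).
\end{equation}
As $N_F\ge\max_i\rho_i\ge\sum_ip_i\rho_i$, this proves \eqref{eq:key1}.

To prove \eqref{eq:key2}, fix $b$. We claim that there are $s_i\in I_i$
and $c_i\in\R$, which do not depend on $g$, such that
\begin{equation}\label{eq:alt}
  \|g+b\|_{F_i}\ge|g(s_i)+c_i|+\rho_i.
\end{equation}
If $\rho_i=0$, take any $s_i\in F_i$ and $c_i:=b_i(s_i)$. Otherwise the
Hahn--Banach theorem provides a signed measure on $F_i$, of total
variation one, that annihilates affine functions and integrates $b_i$ to
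$\rho_i$. Such a measure has the form $\frac12(\nu_+-\nu_-)$, where
$\nu_\pm$ are probability measures on $F_i$ with a common mean $s_i$. Let
$c_i:=\frac12\int b_i\,d(\nu_++\nu_-)$. Then
$\int(g+b)\,d\nu_\pm=g(s_i)+c_i\pm\rho_i$, and \eqref{eq:alt} follows.

The numbers $p_i-\theta/m$ are nonnegative and sum to $1-\theta$. Hence
\begin{equation}\label{eq:split}
  \|g+b\|_F\ge\theta\max_i\big(|g(s_i)+c_i|+\rho_i\big)
  +\sum_i\Big(p_i-\frac\theta m\Big)\rho_i.
\end{equation}
We bound the energy of the first term, as a potential in $g$ alone, in
three steps.

First, regard this energy as a function $\Phi(c)$ of $c\in\R^m$, with the
$s_i$ and $\rho_i$ held fixed. It is convex by
Lemma~\ref{lem:rules}(iii), and it is even by the symmetry $g\mapsto-g$.
So $\Phi(c)\ge\Phi(0)$.

Second, $|y_i(g)-g(s_i)|\le R(g)$ for all $i$, where
\[
  R(g):=\max_i\big|g(i/m)-g((i-1)/m)\big|+|g(1)|+|\mu(g)|.
\]
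By \eqref{eq:cheap} and Lemma~\ref{lem:rules}(iv), $\En(R)\le9$. Another
application of that rule gives
\[
  \Phi(0)\ge\Psi(\rho)-9,\qquad\text{where}\quad
  \Psi(\rho):=\En\Big(\theta\max_i\big(|y_i|+\rho_i\big)\Big).
\]

Third, $\Psi$ is convex on $\R_+^m$ by Lemma~\ref{lem:rules}(iii), and it
is invariant under cyclic shifts by \eqref{eq:cyclic}. Average over the
$m$ shifts of $\rho$. With $\bar\rho:=m^{-1}\sum_i\rho_i$, we obtain
\[
  \Psi(\rho)\ge\Psi(\bar\rho,\dots,\bar\rho)
  =\theta^{2/3}\ee_m+\theta\bar\rho.
\]

These three steps and \eqref{eq:split} show that for every fixed $b$,
\[
  \En\big(g\mapsto\|g+b\|_F\big)\ge\theta^{2/3}\ee_m-9+\sum_ip_i\rho_i.
\]
Now \eqref{eq:key2} follows from Lemma~\ref{lem:rules}(ii),
\eqref{eq:fine}, and Lemma~\ref{lem:affine}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}: Existence of $\kappa$]
Let $m,n\ge2$. Apply \eqref{eq:key2} with $F_i=(i-1+T_n)/m$, $p_i=1/m$,
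and $\theta=1$. By \eqref{eq:scale},
\[
  \ee(T_{mn})\ge\ee_m+\ee(T_n)-19.
\]
In the other direction, with $b_i$ as above,
$\|f\|_{T_{mn}}\le\|f\|_{T_m}+\max_i\|b_i\|_{F_i}$. By scaling, each of
the $m$ seminorms $\|b_i\|_{F_i}$ has $\Lambda=\lambda_n^\circ/m$.
Lemmas~\ref{lem:rules}(iv) and~\ref{lem:ims} give
\[
  \En(\|\cdot\|_{T_{mn}})\le\En(\|\cdot\|_{T_m})+3(\lambda_n^\circ/4)^{1/3}.
\]
In view of \eqref{eq:same}, we have proved that
\begin{equation}
  |\ee_{mn}-\ee_m-\ee_n|\le a.
\end{equation}
Thus $k\mapsto\ee_{2^k}+a$ is subadditive and $k\mapsto\ee_{2^k}-a$ is
superadditive. By Fekete's lemma there is $\alpha\ge0$ such that
$|\ee_{2^k}-\alpha\ln2^k|\le a$ for all $k$.

If $m\le n$, then each $s\in T_m$ is within $1/n$ of some $s'\in T_n$. The
squared norms of the $m$ functionals $f(s)-f(s')$ sum to at most one. So
$\En(\|\cdot\|_{T_m})\le\En(\|\cdot\|_{T_n})+3$, by \eqref{eq:cheap} and
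Lemma~\ref{lem:rules}(iv). We can therefore compare any $m$ with the
adjacent powers of two, and conclude that
\begin{equation}\label{eq:alpha}
  |\ee_m-\alpha\ln m|\le a\qquad\text{for all }m\ge1.
\end{equation}
Define $\kappa$ by $\alpha=3(\kappa/4)^{1/3}$. Then \eqref{eq:same} gives
the estimate of the theorem, both for $\lambda_m$ and for
$\lambda_m^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}: Bounds on $\kappa$]
We work on the hyperplane $\{\bar x=0\}$. By \eqref{eq:cyclic}, $y=Ax$ for
a circulant matrix $A$ with singular values
$\sigma_k=(2\sqrt m\sin(\pi k/m))^{-1}$, $1\le k<m$. Note that
\[
  \Sigma:=\frac1{\sqrt m}\sum_k\sigma_k=\frac{\ln m}{\pi}+O(1).
\]

Let $\psi$ be a test function that vanishes on $\{\max_i|y_i|\ge1\}$. Let
$v_k$ be the second moment, under $\psi^2$, of the coordinate of $x$ along
the $k$th singular vector. Then $\sum_k\sigma_k^2v_k\le m$. The Heisenberg
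and Cauchy--Schwarz inequalities give
\[
  \int\tfrac12|\nabla\psi|^2\ge\sum_k\frac1{8v_k}\ge\frac{\Sigma^2}8 .
\]
So $\Lambda(\max_i|y_i|)\to\infty$, and $\ee_m\to\infty$ by
\eqref{eq:same}. Because the error in \eqref{eq:alpha} is bounded, this
forces $\alpha>0$. Hence $\kappa>0$.

Next fix $t>0$, and let $\psi^2$ be the centered Gaussian density with
covariance $C:=t\sqrt m\,(A^{\mathsf T}A)^{-1/2}$. Then
$\int\frac12|\nabla\psi|^2=\frac18\operatorname{tr}C^{-1}=\Sigma/(8t)$.
Under $\psi^2$ each $y_i$ is centered normal with variance $t\Sigma$. Put
$z:=(2\ln m-\ln\ln m)^{1/2}$ and $u:=z\sqrt{t\Sigma}$. For large $m$,
\[
  \E\max_i|y_i|\le u+m\,\E(|y_1|-u)^+
  \le u+m\sqrt{t\Sigma}\,z^{-2}e^{-z^2/2}=u+O(1).
\]
With $\tau:=\sqrt{2t/\pi}$ we have
$u=\tau(\ln m-\frac14\ln\ln m)+O(1)$. Consequently,
\[
  \ee_m\le\Big(\frac1{4\pi^2\tau^2}+\tau\Big)\ln m
  -\frac\tau4\ln\ln m+O(1).
\]
Once again the error in \eqref{eq:alpha} is bounded, and so
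$\alpha<(4\pi^2\tau^2)^{-1}+\tau$ \emph{strictly}, for every $\tau>0$. The
right side attains its minimum, $3(16\pi^2)^{-1/3}$. Therefore
$\kappa<1/(4\pi^2)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:square} and~\ref{thm:sets} and
Their Corollaries}

Fix finitely many nodes in $[0,1]$, and let $\beta_t$ be the polygonal
interpolation of $B(\cdot,t)$ at these nodes. Then $\beta$ is a standard
Brownian motion in the corresponding space of polygons. The next lemma
uses this to pass from eigenvalues to probabilities, with explicit
dependence on the dimension.

\begin{lemma}\label{lem:transfer}
For every seminorm $N$ on a Euclidean space and every $r>0$,
\begin{equation}\label{eq:tr1}
  \P\Big\{\sup_{t\le1}N(\beta_t)\le r\Big\}\ge e^{-\Lambda(N)/r^2}.
\end{equation}
For every nonempty finite $F\subset[0,1]$ and all $r,\delta>0$,
\begin{equation}\label{eq:tr2}
  \phi_F(r)\ge\frac{\Lambda(\|\cdot\|_F)}{(r+\delta)^2}-\#F-\frac2{\delta^2}.
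\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:tr1} we may assume that $N$ is a norm. Let $\psi\ge0$ be the
principal Dirichlet eigenfunction of $\{N<r\}$, and let $x$ be a point
where it is largest. Then
\[
  e^{-\Lambda(N)/r^2}\psi(x)
  =\E\Big[\psi(x+\beta_1);\ \sup_{t\le1}N(x+\beta_t)<r\Big]
  \le\psi(x)\,\P\Big\{\sup_{t\le1}N(\beta_t)\le r\Big\},
\]
by Anderson's inequality.

For \eqref{eq:tr2} we may delete the point $0$ from $F$. Write
$F=\{s_1<\dots<s_n\}$ and $s_0:=0$. We work in the $n$-dimensional space
of polygons that have nodes in $F$ and are constant after $s_n$. Let
\[
  A:=\{\|f\|_F<\delta\},\qquad
  Q_c:=\Big\{\max_i|f(s_i)-f(s_{i-1})|\le c\Big\}.
\]
The map from values to increments has determinant one. So the volumes
satisfy $|Q_{3\delta}|=3^n|A|$.

Let $\Omega$ be the event that $\sup_{t\le1}\|\beta_t\|_F\le r$ and
$\beta_1\in Q_\delta$. By \eqref{eq:tr1} and Lemma~\ref{lem:rules}(iv),
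$\P\{\beta_1\in Q_\delta\}\ge e^{-\pi^2/(8\delta^2)}$. Royen's inequality
then gives $\P(\Omega)\ge\exp\{-\phi_F(r)-2\delta^{-2}\}$.

On $\Omega$, for every $x\in A$, the path $x+\beta$ stays in
$\{\|f\|_F<r+\delta\}$ up to time one and ends in $Q_{3\delta}$. Let $P_1$
be the time-one transition operator of Brownian motion killed on leaving
that domain. Its norm on $L^2$ is
$\exp\{-\Lambda(\|\cdot\|_F)/(r+\delta)^2\}$. Therefore,
\[
  |A|\,\P(\Omega)\le\langle\mathbf 1_A,P_1\mathbf 1_{Q_{3\delta}}\rangle
  \le3^{n/2}|A|\exp\Big\{-\frac{\Lambda(\|\cdot\|_F)}{(r+\delta)^2}\Big\}.
\]
Since $3^{1/2}<e$, this proves \eqref{eq:tr2}.
\end{proof}

Let $\pi_MB$ be the polygonal interpolation of $B$, in the variable $s$,
at the multiples of $1/M$. The remainder $B-\pi_MB$ is independent of
$\pi_MB$. Up to a change of variable, it consists of $M$ independent
copies of $M^{-1/2}$ times the Kiefer process. Hence
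\begin{equation}\label{eq:rest}
  -\ln\P\Big\{\sup_{[0,1]^2}|B-\pi_MB|\le\delta\Big\}=M\,q(\delta\sqrt M),
\end{equation}
where $q(x):=-\ln\P\{\sup_{[0,1]^2}|B(s,t)-sB(1,t)|\le x\}$. The function
$q$ is nonincreasing. It is finite because a centered Gaussian measure on
a separable Banach space charges every ball about the origin.

\begin{proof}[Proof of Theorem~\ref{thm:square}]
The assertions about $\kappa$ are contained in Theorem~\ref{thm:eigen}.
For small $r$, put $L:=\ln(1/r)$, $\delta:=r/L$, and
$m:=\lceil\delta^{-2}\rceil$. By \eqref{eq:tr2} with $F=T_m$, and by
\eqref{eq:tr1} and \eqref{eq:rest},
\[
  \frac{\lambda_m}{(r+\delta)^2}-3m\le\phi(r)
  \le\frac{\lambda_m}{(r-\delta)^2}+m\,q(1).
\]
We have $\lambda_m=O(L^3)$ and $r^2m=O(L^2)$. So
$r^2\phi(r)=\lambda_m+O(L^2)$. By Theorem~\ref{thm:eigen} this equals
$\kappa(\ln m+O(1))^3$. Finally, $\ln m=2(L+\ln L)+o(1)$.
\end{proof}

We prepare for Theorem~\ref{thm:sets} by changing the base in
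\eqref{eq:Gamma}. For a probability measure $p$ on $G$, let
\[
  w_p(I):=|I|^{1/3}p(I)^{2/3},\qquad W_j(p):=\sum_{I\in\I_j}w_p(I).
\]
By H\"older's inequality, subdividing an interval cannot increase its
total weight. Thus $1=W_0\ge W_1\ge\cdots$.

Fix $m=2^k\ge2$. Given $r\in(0,1)$, let $n\ge0$ be the integer with
$m^n\le r^{-2}<m^{n+1}$. Let $\T$ be the collection of all intervals in
$\bigcup_{0\le j<n}\I_{kj}$ that meet $G$. The \emph{children} of
$I\in\I_{kj}$ are its $m$ subintervals in $\I_{k(j+1)}$. Define
\[
  S:=\sup_p\sum_{I\in\T}w_p(I)=\sup_p\sum_{0\le j<n}W_{kj}(p).
\]
Group the generations in \eqref{eq:Gamma} into blocks of length $k$. The
monotonicity of $W_j$ shows that
\begin{equation}\label{eq:base}
  |\Gamma_G(r^2)-S\ln m|\le\ln m.
\end{equation}
In the two halves below, $\eta\in(0,1/4)$ is arbitrary. The base $m$ and
the constants $a$ depend on $\eta$, but never on $G$ or $r$.

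\begin{proof}[Proof of Theorem~\ref{thm:sets}: Lower Bound]
By \eqref{eq:alpha} we can choose $\theta\in(0,1)$ and $m=2^k$ such that
\[
  \theta^{2/3}\ee_m-19\ge(1-\eta)\alpha\ln m.
\]
Let $F$ consist of one point of $G$ from each interval of $\I_{kn}$ that
meets $G$. Then $\#F\le r^{-2}$.

Fix a probability measure $p$ on $G$. Call $I\in\T$ \emph{balanced} if
$p(I)>0$ and each child $J$ of $I$ satisfies $p(J)\ge\theta p(I)/m$. Every
child of a balanced interval meets $G$, and hence meets $F$. Put
$z(I):=p(I)^{2/3}\,\ee(F\cap I)$.

When $I\in\T$ and $p(I)>0$, rescale $I$ to the unit interval and apply
Proposition~\ref{pr:key} with the weights $p(J)/p(I)$. Use
\eqref{eq:key2} if $I$ is balanced, and \eqref{eq:key1} if it is not. By
\eqref{eq:scale}, the result is
\[
  z(I)\ge\sum_{J\text{ child of }I}z(J)
  +(1-\eta)\alpha(\ln m)\,w_p(I)\,\mathbf 1_{\{I\text{ balanced}\}}.
\]
This is trivial when $p(I)=0$. We sum over $\T$ to obtain
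\begin{equation}\label{eq:tree}
  \ee(F)\ge(1-\eta)\alpha\ln m\sum_{I\text{ balanced}}w_p(I).
\end{equation}

The unbalanced intervals have bounded total weight. Indeed,
$m^{-1/3}\sum_ip_i^{2/3}\le1$ on the simplex, with equality only at the
uniform vector. By compactness there is $c=c(m,\theta)>0$ such that
$\sum_Jw_p(J)\le(1-c)w_p(I)$ for every unbalanced $I\in\T$. Therefore,
\[
  c\sum_{I\text{ unbalanced}}w_p(I)
  \le\sum_{I\in\T}\Big(w_p(I)-\sum_{J\text{ child of }I}w_p(J)\Big)
  =W_0-W_{kn}\le1.
\]
Insert this in \eqref{eq:tree}, optimize over $p$, and use
\eqref{eq:base}. We find that $\ee(F)\ge(1-\eta)\alpha\Gamma_G(r^2)-a$.
Lemmas~\ref{lem:ims} and~\ref{lem:affine} then give
\[
  \Lambda(\|\cdot\|_F)^{1/3}\ge(1-\eta)\kappa^{1/3}\Gamma_G(r^2)-a.
\]
Since $\phi_G\ge\phi_F$, inequality \eqref{eq:tr2} with $\delta=\eta r$
yields
\begin{equation}\label{eq:LB}
  \big(r^2\phi_G(r)\big)^{1/3}\ge
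  \frac{1-\eta}{(1+\eta)^{2/3}}\,\kappa^{1/3}\,\Gamma_G(r^2)-a.
\end{equation}
As $\eta$ is arbitrary, this is the required lower bound.
\end{proof}

The other half follows the usual plan for bounding a small-ball
probability from below. We split the field into independent pieces and
allot a part of the radius to each.

\begin{proof}[Proof of Theorem~\ref{thm:sets}: Upper Bound]
This time choose $m=2^k$ so that
$\lambda_m^\circ\le(1+\eta)\kappa\ln^3m$. For $I\in\I_{kj}$ let
$B_I(s,t):=\mathbf 1_I(s)(\pi_{m^{j+1}}B-\pi_{m^j}B)(s,t)$. Then
\begin{equation}\label{eq:levy}
  B=\pi_1B+\sum_{0\le j<n}\ \sum_{I\in\I_{kj}}B_I+(B-\pi_{m^n}B),
\end{equation}
and all the terms are independent. By scaling and \eqref{eq:tr1},
$\P\{\sup_{[0,1]^2}|B_I|\le\delta\}\ge
\exp(-|I|\lambda_m^\circ/\delta^2)$.

Suppose that $n\ge1$. The sum that defines $S$ is a continuous function
of the masses of the shortest intervals in $\T$. Let $p$ be a maximizer.
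All of these masses are positive, because $x^{2/3}$ has infinite slope at
zero. By Lagrange's condition, the sum
$\sum_{I\in\T:\,I\ni s}(|I|/p(I))^{1/3}$ has the same value for all
$s\in G$. Integration against $p$ shows that this value is $S$. So the
numbers
\[
  \delta_I:=\frac{(1-2\eta)r}{S}\Big(\frac{|I|}{p(I)}\Big)^{1/3}
  \qquad(I\in\T)
\]
satisfy
\[
  \sum_{I\in\T:\,I\ni s}\delta_I=(1-2\eta)r\quad(s\in G),\qquad
  \sum_{I\in\T}\frac{|I|}{\delta_I^2}=\frac{S^3}{(1-2\eta)^2r^2}.
\]
If $n=0$, then $\T$ is empty, $S=0$, and there is nothing to choose.

Now require that $\sup|B_I|\le\delta_I$ for all $I\in\T$, and that the
first and last terms of \eqref{eq:levy} be bounded by $\eta r$. Then
$|B|\le r$ on $G\times[0,1]$. By independence, \eqref{eq:tr1}, and
\eqref{eq:rest},
\[
  r^2\phi_G(r)\le\frac{\lambda_m^\circ S^3}{(1-2\eta)^2}
  +\frac{\pi^2}{8\eta^2}+q\big(\eta/\sqrt m\big).
\]
Take cube roots and use \eqref{eq:base} to obtain
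\[
  \big(r^2\phi_G(r)\big)^{1/3}\le
  \frac{(1+\eta)^{1/3}}{(1-2\eta)^{2/3}}\,\kappa^{1/3}\,\Gamma_G(r^2)+a.
\]
Together with \eqref{eq:LB}, this proves the theorem.
\end{proof}

It remains to derive the three corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Let $v_j\le1$ be the total length of the intervals of $\I_j$ that meet $G$.
Then $v_j\downarrow|G|$. For $j\ge k\ge1$ and $x\in[2^{-j-1},2^{-j}]$,
\begin{equation}\label{eq:Kv}
  \frac{v_{j+k}}{1+2^{2-k}}\le x\,\K_G(x)\le(1+2^{-k})\,v_{j-k}.
\end{equation}
The first bound holds because a greedy choice of points from left to
right covers $G$ by at most $\K_G(x)$ intervals of length $x$. The second
holds because an interval of length $l$ contains at most $1+l/x$ points
that are $x$ apart.

Since $k$ is arbitrary, $\D_G(\e)$ and
$(\ln2)\sum_{2^{-j}\ge\e}v_j^{1/3}$ are either both bounded or
asymptotically equivalent as $\e\to0$. By H\"older's inequality,
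$W_j(p)\le v_j^{1/3}$ for every $p$. So $\Gamma_G$ is bounded if $\D_G$
is, and otherwise $\Gamma_G\le(1+o(1))\D_G$.

If $p$ is the measure in the definition of homogeneity, then
\[
  W_j(p)\ge\Big(2^{-j}\Big/\max_{I\in\I_j}p(I)\Big)^{1/3}
  \ge(1-o(1))\big(2^{-j}\K_G(2^{-j})\big)^{1/3}.
\]
When $\D_G(0+)=\infty$, this and \eqref{eq:Kv} show that
$\Gamma_G\sim\D_G$. The first two assertions now follow from
Theorem~\ref{thm:sets}.

Finally, \eqref{eq:Kv} shows that $x\K_G(x)\to|G|$. If $|G|>0$, then
normalized Lebesgue measure on $G$ proves that $G$ is homogeneous, and
$\D_G(r^2)\sim2|G|^{1/3}\ln(1/r)$.
\end{proof}

\begin{remark}\label{rem:cantor}
Consider the Cantor set of the Introduction. Let $p$ be its natural
measure and $l_j:=2^{-j}(j+1)^{-\nu}$. For every $j$,
\[
  x\K_G(x)\le2^j(l_j+x),\qquad
  \frac1{\K_G(x)}\le\sup_sp([s,s+x])\le\frac{x+2l_j}{2^jl_j}.
\]
Take $j\sim\log_2(1/x)$, with $l_j/x\to\infty$ in the first bound and
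$l_j/x\to0$ in the second. It follows that $G$ is homogeneous and that
$x\K_G(x)\sim(\log_2(1/x))^{-\nu}$. Corollary~\ref{cor:entropy} gives the
stated orders.
\end{remark}

\begin{remark}\label{rem:inhom}
The entropy integral can diverge while $\phi_G(r)=O(r^{-2})$. For $i\ge1$
let $J_i$ be the dyadic interval with left endpoint $2^{-i}$ and length
$l_i\in(\frac12 8^{-i}i^{-3},8^{-i}i^{-3}]$. Divide $J_i$ into $2^{2^i}$
intervals of equal length $x_i$. Let $G$ consist of zero and the left
endpoints of all these intervals.

For large $i$ we have $x\K_G(x)\ge l_i/2$ on $[x_i,x_{i-1}]$. This range
contributes at least $1/(ai)$ to $\D_G(0+)$, so $\D_G(0+)=\infty$. On the
other hand, let $p$ be any probability measure on $G$. The dyadic
intervals that contain zero have total weight $O(1)$. Those that contain
$J_i$ but not zero have total weight $O(2^{-i/3})$. Those inside $J_i$ have
total weight $O(2^il_i^{1/3}p(J_i)^{2/3})=O(p(J_i)^{2/3}/i)$. Sum over $i$
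and use H\"older's inequality to see that $\Gamma_G(0+)<\infty$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:OU}]
Suppose that $X=B+R$, where $(B,R)$ is centered, jointly Gaussian, and
continuous, and
\begin{equation}\label{eq:R}
  -\ln\P\Big\{\sup_{[0,1]^2}|R|\le\delta\Big\}\le a\delta^{-2}
  \qquad(0<\delta<1).
\end{equation}
Let $\phi^X_G$ be the analogue of $\phi_G$ for $X$. By Royen's inequality,
for $0<\delta<r<1$,
\[
  \phi_G(r+\delta)-a\delta^{-2}\le\phi_G^X(r)\le\phi_G(r-\delta)+a\delta^{-2}.
\]
The choice $\delta=r/\ln(1/r)$ transfers Theorem~\ref{thm:square} to $X$.
The choice $\delta=\eta r$, with $\eta$ small, transfers
Theorem~\ref{thm:sets}. Here we use the fact that halving $\e$ changes
$\Gamma_G(\e)$ by at most $\ln2$; the range $r\ge1/2$ is absorbed by the
additive constant.

For the last three fields in the corollary, \eqref{eq:R} follows from
\eqref{eq:tr1} and Royen's inequality, applied to the Brownian motions
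$B(1,\cdot)$ and $B(\cdot,1)$.

For $U$, note that $\tilde B(s,t):=\int_0^se^{-u/2}\,d_uB(e^u,t)$ is a
Brownian sheet. By integration by parts, $U=\tilde B+R$ with
$R(s,t):=U_0(t)-\frac12\int_0^sU_u(t)\,du$. Expand $R(\cdot,t)$ in the
Schauder basis. The two endpoint values are Brownian motions in $t$. So are
the $2^j$ coefficients of generation $j$, and their variance at $t=1$ is
at most $4^{-j}$. Require the endpoint values to stay within $c\delta$ of
zero, and the coefficients of generation $j$ to stay within
$c\delta2^{-j/4}$. For a small absolute $c>0$ this forces
$\sup|R|\le\delta$. By \eqref{eq:tr1} and Royen's inequality, the left
side of \eqref{eq:R} is at most
$a\delta^{-2}(1+\sum_j2^j4^{-j}2^{j/2})$. The series converges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lil}]
Put $M(T):=\sup_{[0,T]^2}|B|$ and
$h(T):=T(\ln\ln\ln T)^{3/2}(\ln\ln T)^{-1/2}$. Since $M(T)$ has the law of
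$TM(1)$, Theorem~\ref{thm:square} gives, for each $c>0$,
\begin{equation}\label{eq:BC}
  \P\{M(T)\le c\,h(T)\}=(\ln T)^{-(\kappa+o(1))/c^2}\qquad(T\to\infty).
\end{equation}
If $c<\sqrt\kappa$, these probabilities are summable along $T=\theta^n$
for each $\theta>1$. By the Borel--Cantelli lemma and the monotonicity of
$M$, we have $\liminf M/h\ge c/\theta$ a.s. This proves the lower bound.

If $c>\sqrt\kappa$, let $T_n:=n^n$. On $[0,T_n]^2$ define
\[
  B_n(s,t):=B(s,t)-B(s\wedge T_{n-1},t\wedge T_{n-1}).
\]
This field depends only on the white noise in
$[0,T_n]^2\setminus[0,T_{n-1}]^2$. So the $B_n$ are independent, and $B_n$
is independent of $B-B_n$. By Anderson's inequality,
\[
  \P\{\sup|B_n|\le c\,h(T_n)\}\ge\P\{M(T_n)\le c\,h(T_n)\}.
\]
By \eqref{eq:BC} the right side is not summable. Hence
$\sup|B_n|\le c\,h(T_n)$ infinitely often, a.s. The Gaussian tail of $M(1)$
shows that $M(T_{n-1})=O(T_{n-1}\sqrt{\ln n})=o(h(T_n))$ a.s. Since
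$M(T_n)\le\sup|B_n|+M(T_{n-1})$, we conclude that $\liminf M/h\le c$ a.s.
\end{proof}

\end{document}
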